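\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Spin}{Spin}
\newcommand{\Hur}{\mathrm{Hur}}
\newcommand{\Sec}{\mathrm{Sec}}
\newcommand{\End}{\mathcal{E}nd}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\tw}[1]{\langle #1\rangle}

\title[Hyperelliptic curves with a point of order five]
{The stable rationality of the Hurwitz spaces of hyperelliptic curves with a point of order five in their Jacobian}
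\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

Let $C$ be a hyperelliptic curve of genus $g\geq 2$ and let $\eta\in\Pic^0(C)$ have prime order $\ell$. The pairs $(C,\eta)$ have a moduli space $\mathcal H_{g,\ell}$, defined over $\QQ$ and of dimension $2g-1$. We ask whether the general pair can be written down in terms of free parameters, that is, whether $\mathcal H_{g,\ell}$ is unirational.

For $\ell=2$ and $\ell=3$ the answer is classical, and it is positive in every genus. A point of order two is given by a partition of the Weierstrass points, so each component of $\mathcal H_{g,2}$ is unirational. A point of order three is given by a simply branched triple cover of $\PP^1$, hence by a binary cubic form with polynomial coefficients (see \cite{Miranda}).

For $\ell\geq5$ the pair $(C,\eta)$ defines a dihedral cover of $\PP^1$. The spaces of such covers are irreducible (\cite{ACampo}, \cite{CLP}), and their points over finite fields govern the Cohen--Lenstra statistics of quadratic function fields (\cite{EVW}). Catanese and Perroni have written equations for the torsion condition (\cite{CP}), but little is known about the birational geometry of these spaces. For $\ell=5$ the associated quintic cover is not simply branched, so the unirationality of the usual Hurwitz spaces in degree five (\cite{AC}) does not apply. Elkies has found a rational parametrization of $\mathcal H_{2,5}$ (\cite{Elkies}). To our knowledge, the unirationality of $\mathcal H_{g,5}$ was not known for any $g\geq3$.

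We settle the case $\ell=5$ in all genera. Let $\Hur_g$ be the Hurwitz space of pairs $(\pi\colon C\to\PP^1,\eta)$, where $\pi$ is a double cover of genus $g$ and $\eta$ has order five. The pairs are taken up to isomorphism over $\PP^1$, so that $\mathcal H_{g,5}=\Hur_g/\PGL_2$.

\begin{theorem}\label{main}
For every $g\geq2$ the variety $\Hur_g$ is stably rational over $\QQ$. The moduli space $\mathcal H_{g,5}$ is unirational over $\QQ$ for every $g\geq 2$, and it is stably rational over $\QQ$ if $g$ is even.
\end{theorem}

\begin{corollary}\label{arith}
Let $g\geq2$.
\begin{itemize}
\item[(1)] The hyperelliptic curves over $\QQ$ whose Jacobian has a rational point of order five are Zariski dense in the hyperelliptic locus of genus $g$.
\item[(2)] For finitely many primes $p\nmid 10$, let $C_p$ be a hyperelliptic curve of genus $g$ over $\mathbb F_p$ and let $\eta_p$ be an $\mathbb F_p$-point of order five of its Jacobian. Then there is a pair $(C,\eta)$ over $\QQ$ which reduces to $(C_p,\eta_p)$ at each of these primes.
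\end{itemize}
\end{corollary}

The proof is an induction on $n:=g+1$, and it has three parts.

\medskip\noindent
In the first part we turn the torsion condition into a linear condition on a homogeneous variety. We split the equation $\eta^5\cong\OO_C$ into two trilinear relations between $\eta_A=\eta^2$ and $\eta_B=\eta$:
$$
\eta_A\otimes\eta_A\otimes\eta_B\cong\OO_C,\qquad
\eta_A\otimes\eta_B^{-1}\otimes\eta_B^{-1}\cong\OO_C .
$$
As in Bhargava's treatment of Gauss composition (\cite{Bhargava}), each relation is recorded by a $2\times2\times2$ cube. The two cubes form a pure spinor in $16$ variables, and the repeated factors impose four linear conditions on it. These conditions cut out a sixfold $X$ in the spinor tenfold. It is the section with an action of $\SL_2\times\SL_2$ found by Liu and Manivel (\cite{LM}). We show that $\Hur_g$ is stably birational to a space $\Sec_n$ of sections of a fibration over $\PP^1$ with fibre $X$.

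\medskip\noindent
In the second part we use a $\PP^4$-bundle $Z\to X$ which is also fibred in quadric surfaces over an eight-dimensional quadric $Q$. A lift of a section $x$ to $Z$ is a pair $(x,v)$, where $v$ is a curve of some degree $e$ in $Q$. These pairs form a variety $\mathcal M_{n,e}$. For fixed $x$ they form an open set of a projective space. For fixed $v$ they are the sections of a quadric surface bundle, and these map to the Jacobian of the discriminant curve, as in \cite{HT}. Put $\chi=n-5e+4$. We prove:

\medskip\noindent{\it
(1) If $1\leq\chi\leq8$, then $\mathcal M_{n,e}$ is birational to $\Sec_n\times\PP^{8-\chi}$.

\smallskip\noindent
(2) For fixed $e$ and $\chi\geq1$, the stable birational type of $\mathcal M_{n,e}$ depends only on $\pm\chi$ modulo $4$.}

\medskip\noindent
In the third part we combine (1) and (2) for consecutive values of $e$, and so reduce every $n$ to $n=3$ or $n=4$. These two cases are treated directly in the last section.

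\medskip\noindent
All fields have characteristic zero, except in Corollary \ref{arith}. Projective spaces parametrize lines. We write $\approx$ for stable birational equivalence over $\QQ$.

\section{A sixfold of pairs of cubes}

Let $W$ be a split quadratic space of dimension $10$ over $\QQ$ and let $Q\subset\PP(W)$ be its quadric. The half-spin representations $S^+$ and $S^-$ have dimension $16$ and are dual to each other. Clifford multiplication by $w\in W$ maps $S^\pm$ to $S^\mp$. It defines quadratic maps
$$
\gamma^\pm\colon S^\pm\to W,\qquad (\gamma^\pm(x),w)=\langle wx,x\rangle .
$$
We use the following classical facts (see \cite{Chevalley}, \cite{Kuznetsov}, \cite[\S2]{LM}).
\begin{itemize}
\item[(S1)] The equations $\gamma^\pm=0$ define the tenfolds $\mathbb S^\pm\subset\PP(S^\pm)$ of pure spinors. They are smooth, arithmetically Cohen--Macaulay and projectively dual to each other. Their Picard group is generated by $\OO(1)$ and their canonical bundle is $\OO(-8)$. For $x\in\mathbb S^+$ the space $U_x=\{w\mid wx=0\}$ is maximal isotropic. These spaces form a bundle $U$ with $\det U=\OO(-2)$.
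\item[(S2)] Let $v\neq0$ be isotropic. The kernel $S_v^\pm$ of $v$ on $S^\pm$ equals $vS^\mp$ and has dimension $8$. On it $\gamma^\pm(x)=\varphi_v(x)v$, where $\varphi_v$ is a nondegenerate quadratic form. Up to a nonzero constant, its polar form satisfies $\varphi_v(vs,x)=\langle s,x\rangle$. If $v$ and $v'$ span an isotropic plane, then $S^+_v\cap S^+_{v'}$ has dimension $4$ and consists of pure spinors.
\item[(S3)] (Triality.) The multiplication $(v^\perp/v)\otimes S_v^+\to S_v^-$ identifies $v^\perp/v$ and $S_v^-$ with the two half-spin modules of $(S_v^+,\varphi_v)$.
\end{itemize}

Let $A$ and $B$ be planes with bases $a_0,a_1$ and $b_0,b_1$, and with volume forms $[a_0,a_1]=[b_0,b_1]=1$. Let $T$ be a space of dimension $4$ with a volume form, which identifies $\Lambda^2T$ with $\Lambda^2T^*$. Take $W=\Lambda^2T\oplus(A\otimes B)$. Under $\Spin_6\times\Spin_4=\SL(T)\times\SL(A)\times\SL(B)$ we have
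$$
S^+=(A\otimes T)\oplus(T^*\otimes B),\qquad S^-=(A\otimes T^*)\oplus(T\otimes B).
$$
Write a spinor as $(\alpha,\beta)$, with $\alpha=\sum a_i\otimes\alpha^i$ and $\beta=\sum\beta^l\otimes b_l$. Then
$$
\gamma^\pm(\alpha,\beta)=\big(c_1\,\alpha^0\wedge\alpha^1+c_2\,\beta^0\wedge\beta^1,\ \ c_3\textstyle\sum\langle\alpha^i,\beta^l\rangle\, a_i\otimes b_l\big)
$$
for some nonzero rational constants $c_1,c_2,c_3$.

Now take $T=A\otimes B$, and identify it with $T^*$ by $\langle a\otimes b,a'\otimes b'\rangle=[a,a'][b,b']$. The group $G:=\SL(A)\times\SL(B)$ then acts on all the data, and a spinor is a pair of cubes
$$
\alpha\in A\otimes A\otimes B,\qquad \beta\in A\otimes B\otimes B.
$$
We identify $\Lambda^2T$ with $S^2A\oplus S^2B$ by $(a\otimes b)\wedge(a'\otimes b')\mapsto([b,b']aa',[a,a']bb')$. Let $\theta_A(\alpha),\theta_B(\alpha)$ be the components of $\alpha^0\wedge\alpha^1$, and let $\theta_A(\beta),\theta_B(\beta)$ be those of $\beta^0\wedge\beta^1$. The identification $\Lambda^2T^*=\Lambda^2T$ has become the Hodge star, which has opposite eigenvalues on $S^2A$ and $S^2B$. Hence $\mathbb S^+$ is defined by
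\begin{equation}\label{pure}
\theta_A(\alpha)=\kappa\,\theta_A(\beta),\qquad
\theta_B(\alpha)=-\kappa\,\theta_B(\beta),\qquad
\langle\alpha^i,\beta^l\rangle=0,
\end{equation}
with $\kappa\in\QQ^*$. Transforming both cubes by $(h_A,h_B)\in\GL(A)\times\GL(B)$ multiplies $\kappa$ by $\det h_A/\det h_B$. After such a change of coordinates we assume that $\kappa=1$.

\begin{definition}
Let $\Sigma=(S^2A\otimes B)\oplus(A\otimes S^2B)\subset S^+$ and let $L=\Sigma^\perp\subset S^-$. We define:
\begin{itemize}
\item $X:=\mathbb S^+\cap\PP(\Sigma)$;
\item $\Delta(\alpha,\beta):=$ the discriminant of the binary quadric $\theta_A(\alpha)$;
\item $q_v:=$ the quadratic form $s\mapsto(\gamma^-(s),v)$ on $L$, for $v\in W$.
\end{itemize}
\end{definition}

\begin{lemma}\label{veronese}
The map $v\mapsto q_v$ is an isomorphism $W\to S^2L^*$, and $\det q_v=0$ is a reduced divisor on $Q$. The variety $X$ is a smooth, projectively normal sixfold, with $\Pic X=\mathbb Z\,\OO(1)$ and $\omega_X=\OO(-4)$.
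\end{lemma}

\begin{proof}
The space $L\cong A\oplus B$ consists of the pairs of cubes which are skew in the repeated factor. The formula for $\gamma^-$ shows that, up to nonzero constants in the three components,
$$
\gamma^-(a,b)=(a^2,b^2,a\otimes b)\in S^2A\oplus S^2B\oplus(A\otimes B)=W .
$$
This proves the first assertion. It also shows that $\PP(L)\cap\mathbb S^-=\emptyset$. So no hyperplane containing $\PP(\Sigma)$ is tangent to $\mathbb S^+$, and $X$ is a transversal linear section. Its properties follow from (S1), the Lefschetz theorem and adjunction.

Let $c$ be the equation of $Q$. Every effective divisor on $Q$ is cut out by a hypersurface. So if our divisor is not reduced, then $\det q_v=f_1^2f_2+cf_3$ with $\deg f_1>0$. The determinantal quartic is then singular along $f_1=c=f_3=0$, a set of dimension at least $6$. Its singular locus is the variety of forms of rank at most two, which is irreducible of dimension $6$. So this variety lies on $Q$. But it is the secant variety of a nondegenerate variety, and therefore lies on no quadric.
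\end{proof}

\begin{lemma}\label{normalform}
Let $(\alpha,\beta)$ be a geometric point of $X$ with $\Delta\neq0$. In suitable unimodular bases of $A$ and $B$,
\begin{equation}\label{nf}
\begin{aligned}
\alpha&=u_0\,a_0\otimes a_0\otimes b_0+u_1\,a_1\otimes a_1\otimes b_1,\\
\beta&=w_0\,a_0\otimes b_1\otimes b_1+w_1\,a_1\otimes b_0\otimes b_0,
\end{aligned}
\end{equation}
with $u_0u_1=w_0w_1\neq 0$. Moreover $\Delta=0$ is a reduced divisor on $X$.
\end{lemma}

\begin{proof}
The quartic $\Delta$ is Cayley's hyperdeterminant of $\alpha$. When it is not zero, $\alpha$ is in a unique way a sum of two decomposable tensors, and their factors form a basis in each of the three slots. By uniqueness both summands are symmetric in the first two slots. This gives the form of $\alpha$. The last equations of \eqref{pure} put $\beta^0$ and $\beta^1$ in the span of $a_0\otimes b_1$ and $a_1\otimes b_0$. Since $\beta$ is symmetric in its last two slots, it has the stated form.

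Any pair of the form \eqref{nf} satisfies $\langle\alpha^i,\beta^l\rangle=0$ and
\begin{equation}\label{thetas}
\begin{aligned}
(\theta_A(\alpha),\theta_B(\alpha))&=u_0u_1\,(a_0a_1,\ b_0b_1),\\
(\theta_A(\beta),\theta_B(\beta))&=w_0w_1\,(a_0a_1,\ -b_0b_1).
\end{aligned}
\end{equation}
So it lies on $X$ exactly when $u_0u_1=w_0w_1$. In particular $\Delta$ does not vanish identically on $X$.

The components of $\Delta=0$ are $G$-stable. By Lemma \ref{veronese}, a multiple component would be cut out by a $G$-invariant form of degree $1$ or $2$ on $\Sigma$. There is no such form, because $\Sigma$ is the sum of two non-isomorphic irreducible symplectic representations.
\end{proof}

We will need the incidence variety
$$
Z:=\{(x,v)\in X\times Q\mid vx=0\}=\PP(U|_X).
$$
Its fibre over $v\in Q$ is the quadric $\varphi_v=0$ in $\PP(R_v)$, where $R_v:=S_v^+\cap\Sigma$. Let $V\subset Q$ be the Veronese threefold $\gamma^-(\PP(L))$. If $vs=0$ for some nonzero $s\in L$, then $v\in V$ by (S2). So for $v\notin V$ multiplication by $v$ embeds $L$ in $S_v^+$. Again by (S2),
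\begin{equation}\label{complement}
R_v=(vL)^\perp\subset S_v^+,\qquad \varphi_v|_{vL}\ \text{is a nonzero constant multiple of}\ q_v .
\end{equation}
Thus $Z$ is a quadric surface bundle over $Q\setminus V$, with discriminant $\det q_v$.

\section{Points of order five as sections}

We first twist the constructions of Section 1 over $\PP^1$. Give weight $-1$ to $a_0,b_0$ and weight $1$ to $a_1,b_1$. This grades every $G$-module $M=\bigoplus M_w$. The weights of $W$ are even and those of $S^\pm$ are odd. Fix $\eps\in\{0,1\}$ and put
$$
M\tw n:=\bigoplus_w M_w\otimes\OO_{\PP^1}\Big(\frac{n+\eps w}{2}\Big),
$$
whenever these degrees are integers. An equivariant map $M\otimes M'\to M''$ induces maps $M\tw n\otimes M'\tw{n'}\to M''\tw{n+n'}$. In this way $X$, $Q$ and $Z$ give Zariski locally trivial fibrations
$$
\mathcal X\subset\PP(\Sigma\tw\eps),\qquad \mathcal Q\subset\PP(W\tw0),\qquad \mathcal Z\subset\mathcal X\times_{\PP^1}\mathcal Q
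$$
over $\PP^1$. They are products if $\eps=0$.

A section of such a fibration is \emph{free} if its normal bundle is globally generated. At a free section the scheme of sections is smooth, and so is the evaluation map (see \cite[II.3]{Kollar}). Hence a general deformation of a free section avoids a given subset of codimension two and is transversal to a given reduced divisor.

\begin{definition}
Let $n\geq3$ and let $\eps\equiv n\pmod 2$. Then $\Sec_n$ is the set, with its reduced structure, of the points $x\in\PP(H^0(\Sigma\tw n))$ such that $\gamma^+(x)=0$ and $\Delta(x)\in H^0(\OO(2n))$ has $2n$ distinct zeros.
\end{definition}

Such an $x$ vanishes nowhere, so $\Sec_n$ is open in the space of sections of $\mathcal X$. We will see in Section 4 that it is not empty.

The hyperelliptic involution $\iota$ sends $\eta$ to $\eta^{-1}$. So the objects of $\Hur_g$ have no automorphisms, and $\Hur_g$ is a fine moduli space. It is finite and \'etale over the space of reduced divisors of degree $2g+2$ on $\PP^1$. It is geometrically irreducible, because the monodromy of the hyperelliptic family on the $5$-torsion is the whole symplectic group (\cite{ACampo}).

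\begin{theorem}\label{dictionary}
Let $n=g+1\geq3$. If $\Sec_n$ is not empty, then it is geometrically irreducible and $\Sec_n\approx\Hur_g$.
\end{theorem}

\begin{proof}
Put $E_A=A^*\tw{-n}$ and $E_B=B^*\tw{-n}$. Each is the balanced bundle of rank $2$ and degree $-n$. A section $x=(\alpha,\beta)$ of $\Sigma\tw n$ is a pair of trilinear forms
$$
\alpha\colon E_A\otimes E_A\otimes E_B\to\OO(-n),\qquad
\beta\colon E_A\otimes E_B\otimes E_B\to\OO(-n).
$$

(1) \emph{From a section to a torsion point.} Identify $S^2A$ equivariantly with the traceless endomorphisms of $A^*$, so that $a_0a_1$ acts as $\mathrm{diag}(1,-1)$. Do the same for $B$. For $x\in\Sec_n$, the sections $\theta_A(\alpha)$ and $\theta_B(\alpha)$ become maps
$$
\theta\colon E_A(-n)\to E_A,\qquad\theta\colon E_B(-n)\to E_B .
$$
By \eqref{nf} and \eqref{thetas}, the following identities hold wherever $\Delta(x)\neq0$, and hence everywhere:
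\begin{gather*}
\theta^2=\Delta(x),\qquad
\alpha(\theta\xi,\xi',\zeta)=\alpha(\xi,\theta\xi',\zeta)=\alpha(\xi,\xi',\theta\zeta),\\
\beta(\theta\xi,\zeta,\zeta')=-\beta(\xi,\theta\zeta,\zeta')=-\beta(\xi,\zeta,\theta\zeta').
\end{gather*}
Let $\pi\colon C\to\PP^1$ be the curve $y^2=\Delta(x)$, which is smooth of genus $g$. Let $y$ act by $\theta$. Then $E_A=\pi_*\eta_A$ and $E_B=\pi_*\eta_B$ for line bundles $\eta_A,\eta_B$ on $C$. They have degree $0$, since $\chi(E_A)=\chi(E_B)=1-g$.

The identities say that $\alpha$ factors through $\pi_*(\eta_A^2\otimes\eta_B)$ and that $\beta$ factors through $\pi_*(\eta_A\otimes\iota^*\eta_B^2)$. Duality for $\pi$ gives $\mathrm{Hom}(\pi_*\mathcal F,\OO(-n))=\mathrm{Hom}(\mathcal F,\OO_C)$ for every line bundle $\mathcal F$ on $C$. Since $\alpha$ and $\beta$ are not zero, we obtain
$$
\eta_A^2\otimes\eta_B\cong\OO_C,\qquad \eta_A\cong\eta_B^2 .
$$
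So $\eta:=\eta_B$ satisfies $\eta^5\cong\OO_C$. It is not trivial, because $H^0(E_B)=0$. Note also that the module structures determine each of $\alpha$ and $\beta$ up to a scalar. We have defined a morphism
$$
\tau\colon\Sec_n\to\Hur_g^o,
$$
where $\Hur^o_g\subset\Hur_g$ is the open set on which $\pi_*\eta$ and $\pi_*\eta^2$ are balanced.

(2) \emph{The map $\tau$ has Zariski local sections.} The obstruction to representing the universal class $\eta$ by a line bundle lies in the Brauer group of the base. It is killed by $5$, and also by $2$ since $C$ has a divisor of degree two. So it vanishes. Zariski locally on $\Hur^o_g$ we can therefore choose an equation $y^2=f$ for $C$, isomorphisms $\pi_*\eta^2\cong E_A$ and $\pi_*\eta\cong E_B$, and trivializations of $\eta^5$ and $\eta^2\otimes\iota^*\eta^2$. Multiplication, followed by the projection $\pi_*\OO_C\to\OO(-n)$, then defines a section $(\alpha,\beta)$ of $\Sigma\tw n$.

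Let $y_A,y_B$ denote the actions of $y$ on $E_A,E_B$. Where $f\neq0$, the pair $(\alpha,\beta)$ has the form \eqref{nf} in eigenbases of $y_A,y_B$, with nonzero coefficients. Hence $\langle\alpha^i,\beta^l\rangle=0$, and by \eqref{thetas}
$$
(\theta_A(\alpha),\theta_B(\alpha))=\lambda\,(y_A,y_B),\qquad
(\theta_A(\beta),\theta_B(\beta))=\mu\,(y_A,-y_B)
$$
for nonzero rational functions $\lambda,\mu$ on $\PP^1$. Since $y_A^2=f$ has simple zeros, $y_A$ vanishes nowhere. So $\lambda$ and $\mu$ are regular, hence constant along $\PP^1$. We make them equal by composing $\pi_*\eta^2\cong E_A$ with an automorphism of suitable determinant. Then $(\alpha,\beta)$ satisfies \eqref{pure}, it has $\Delta=\lambda^2f$, and $\tau$ maps it to $(\pi,\eta)$.

(3) \emph{The fibres of $\tau$.} Consider the group
$$
\Gamma=\{(h_A,h_B)\in\Aut E_A\times\Aut E_B\mid\det h_A=\det h_B\}/\mathbb G_m,
$$
where $\mathbb G_m$ is the diagonal group of scalars. It is connected. It is stably rational, being the base of a $\mathbb G_m$-torsor with rational total space. It acts on the fibres of $\tau$, and we claim that the action is simply transitive on geometric fibres.

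Suppose that $\tau(x)=\tau(x')$. By (1) there is $h\in\Aut E_A\times\Aut E_B$ with $x'=(c\,h\alpha,c'h\beta)$ for nonzero scalars $c,c'$. The map $(u,w)\mapsto(u^2w,uw^2)$ is surjective on $\mathbb G_m^2$, so we can absorb these scalars in $h$. As $x$ and $hx$ both satisfy \eqref{pure}, we get $\det h_A=\det h_B$.

Suppose now that $h$ fixes the point $x$. Then it conjugates $\theta$ to $\pm\theta$, with the same sign on $E_A$ and $E_B$. The minus sign would give $\eta\cong\iota^*\eta$, which is false. So $h_A,h_B$ are $\OO_C$-linear, and hence are scalars $u,w$. They satisfy $u^2w=uw^2$, so $u=w$. This proves the claim.

By (2) and (3), $\Sec_n$ is geometrically irreducible and birational to $\Hur_g\times\Gamma$.
\end{proof}

\section{Sections of quadric surface bundles}

In this section $K$ is any field of characteristic zero.

\begin{definition}
Let $e\geq1$. A \emph{quadric bundle of type $(e,\eps)$} is given by a quadratic form on $\mathcal R=\OO^2\oplus\OO(-\eps)^2$ over $\PP^1_K$, with values in $\OO(e-\eps)$, whose discriminant has $4e$ distinct zeros.
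\end{definition}

Let $\Phi$ be the variety of lines in the fibres of such a bundle. Its Stein factorization is
$$
\Phi\xrightarrow{\ p\ }Y\xrightarrow{\ \varpi\ }\PP^1,
$$
where $\varpi$ is the double cover branched along the discriminant. The curve $Y$ has genus $g':=2e-1$. Locally in the \'etale topology of $\PP^1$, the quadratic form is the determinant on Hermitian $2\times2$ matrices over $\OO_Y$. This local model gives the following standard facts (see \cite[\S3]{HT} and \cite{ABB}).
\begin{itemize}
\item[(Q1)] The map $p$ is a smooth conic bundle. The quadric bundle, with the vertices of its singular fibres removed, is the Weil restriction of $\Phi$ along $\varpi$. So its sections $x$ correspond to the sections $\sigma$ of $p$. If $N$ is the normal bundle of $\sigma$, then the normal bundle of $x$ is $\varpi_*N$.
\item[(Q2)] Over $\overline K$ we have $\Phi=\PP(F)$ for a bundle $F$ of rank two on $Y$, and the even Clifford algebra of $\mathcal R$ is $\varpi_*\End F$.
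\end{itemize}

Hassett and Tschinkel observed that the sections of large height form an open set of a projective bundle over a Picard variety of $Y$ (\cite{HT}). We need this down to the smallest height allowed by Riemann--Roch. In the next two lemmas we work over $\overline K$.

\begin{lemma}\label{numerics}
Let the section $x$ be given by a subbundle $\OO(-m)\subset\mathcal R$. Then $m\geq0$ and $\sigma^2=2m+e-\eps$, and both summands of $\varpi_*N$ have degree at most $2m$. If $\eps=1$, there are at most two sections with $m=0$.
\end{lemma}

\begin{proof}
Clearly $m\geq 0$. The normal bundle sequence of $x$ is
$$
0\to\varpi_*N\to(\mathcal R/\OO(-m))(m)\to\OO(2m+e-\eps)\to0 .
$$
So $\deg\varpi_*N=2m-e-\eps$, and $\sigma^2=\deg N=\deg\varpi_*N+2e$. The bundle $\mathcal R/\OO(-m)$ has degree $m-2\eps$, and its three summands have degree at least $-\eps$. Hence they have degree at most $m$.

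If $\eps=1$, the sections with $m=0$ are the constant isotropic lines in $\OO^2\subset\mathcal R$. If there were three of them, $\OO^2$ would be isotropic. Then $\varpi$ would have a section, which is impossible.
\end{proof}

\begin{lemma}\label{bound}
A family of sections of $p$ with self-intersection $k\leq2g'-2$ has dimension at most $k/2$.
\end{lemma}

\begin{proof}
Suppose not. Take an irreducible component of the space of sections, of dimension $\delta\geq(k+1)/2$, with $k\le 2g'-2$ as small as possible. By Lemma \ref{numerics} we have $k\geq0$, so $\delta\geq1$. A general member $\sigma$ satisfies
$$
h^0(N)\geq\delta>k/2\geq k+1-g'=\chi(N).
$$
Therefore $\varpi_*N=\OO(a)\oplus\OO(b)$ with $a+1\geq\delta$ and $b\leq-2$. The line bundle $N\otimes\varpi^*\OO(-a)$ is effective, and its degree $\nu=k-2a$ is $0$ or $1$. So $N$ moves in a family of dimension at most $\nu$. Since $N=\det p_*\OO(\sigma)$, it determines the linear equivalence class of $\sigma$ up to finitely many choices. Hence
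$$
\dim|\sigma|\geq\delta-\nu .
$$

We claim that $\dim|\sigma|\leq1$. The bundle $E=\varpi_*p_*\OO(\sigma)$ fits in an exact sequence
$$
0\to\OO\oplus\OO(-2e)\to E\to\OO(a)\oplus\OO(b)\to0 .
$$
Its global sections lie in the preimage of $\OO(a)$. This preimage has rank three and negative degree, because $a\leq g'-1<2e$. So $E$ has at most two summands of nonnegative degree, and $h^0(E(-1))\geq h^0(E)-2$. Let $H$ be the pull-back to $\Phi$ of a point of $\PP^1$. If $\dim|\sigma|\geq2$, the systems $|\sigma-H|$ are not empty, and together they form a family of dimension at least $\delta-2$. Its general member is the sum of a section $\sigma'$ and of $j\geq0$ fibres of $p$. Then $\sigma'^2=k-4-2j$, and $\sigma'$ moves in a family of dimension at least $\delta-2-j\geq(\sigma'^2+1)/2$. This contradicts the minimality of $k$ and proves the claim.

It follows that $\delta\leq1+\nu$, so $k\in\{0,1,3\}$. We exclude these values using Lemma \ref{numerics}.

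If $k=0$, then $m=0$ and $e=\eps=1$. There are only finitely many such sections, a contradiction.

If $k$ is $1$ or $3$, then $e-\eps=k-2m$ is odd and is at most $k-a\leq2$. So $e-\eps=1$. Since $k\leq4e-4$, we have $e=2$, $\eps=1$ and $g'=3$. In this case every section has self-intersection at least $1$, and only finitely many have self-intersection $1$. So $k=3$ and $\delta=2$. Thus $|\sigma|$ is a pencil, and the class of $\sigma$ is not constant.

The pencil has a base point, since $\sigma^2>0$. The member through a second point of the same fibre of $p$ contains that fibre. So it has the form $\sigma_1+p^{-1}(z)$ with $\sigma_1^2=1$. There are finitely many choices for $\sigma_1$, so $z$ is a general point of $Y$. Let $N_1$ be the normal bundle of $\sigma_1$. Then $N=N_1(2z)$ and $h^1(N_1)\leq2$. As $z$ is general, $h^1(N)=0$. This contradicts $b\leq-2$.
\end{proof}

A divisor class $D$ on $\Phi$ of degree one on the fibres of $p$ has $h^2(D)=0$ and
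$$
\chi(D)=D^2+2-2g'\equiv e-\eps\pmod2 .
$$

\begin{definition}
Let $\chi\equiv e-\eps\pmod 2$. We define the following schemes over $K$:
\begin{itemize}
\item $P_\chi$ is the component of the Picard scheme of $\Phi$ formed by the classes $D$ of fibre degree one with $\chi(D)=\chi$;
\item $\Div_\chi$ is the scheme of effective divisors with class in $P_\chi$;
\item $M_\chi\subset\Div_\chi$ is the open set of sections of $p$.
\end{itemize}
\end{definition}

Each $P_\chi$ is a torsor under the Jacobian of $Y$.

\begin{theorem}\label{quadrics}
For every quadric bundle of type $(e,\eps)$ the following hold.
\begin{itemize}
\item[(1)] If $\chi\geq0$, a general $D\in P_\chi$ has $h^1(D)=0$.
\item[(2)] If $\chi\geq1$, then $M_\chi$ is geometrically irreducible and dominates $P_\chi$.
\item[(3)] If $\chi,\chi'\geq1$ and $\chi'\equiv\pm\chi\pmod4$, then $M_\chi$ and $M_{\chi'}$ are stably birational over $K$.
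\end{itemize}
\end{theorem}

\begin{proof}
A member of $\Div_\chi$ is the sum of a section and of some fibres. Each fibre adds one parameter and raises the self-intersection by two. So Lemma \ref{bound} gives
\begin{equation}\label{dimneg}
\dim\Div_\chi\leq g'-1+\chi/2\qquad\text{for }\chi\leq0 .
\end{equation}
Put $D^\dagger=p^*K_Y-K_{\Phi/Y}-D$. Then $p_*\OO(D^\dagger)=(p_*\OO(D))^*\otimes\omega_Y$. So $D\mapsto D^\dagger$ is an isomorphism $P_\chi\to P_{-\chi}$, and $h^1(D)=h^0(D^\dagger)$ by Serre duality on $Y$.

(1) By \eqref{dimneg}, $\dim\Div_{-\chi}<g'$. So $D^\dagger$ is not effective for general $D$.

(2) For $\chi\geq0$ we have $h^0(D)=h^0(D^\dagger)+\chi$. By \eqref{dimneg}, the members of $\Div_\chi$ with $h^1>0$ form a set of dimension at most
$$
(g'-1-\chi/2)+\chi=g'-1+\chi/2 .
$$
There are no other members if $\chi=0$. If $\chi\geq1$, the other members form, over $\overline K$, a $\PP^{\chi-1}$-bundle $\Div^o_\chi$ over a dense open set of $P_\chi$. It has dimension $g'-1+\chi$. Together with \eqref{dimneg}, this shows that $\dim\Div_\chi\leq g'-1+\chi$ for all $\chi\geq-1$.

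Now let $\chi\geq1$. The reducible members of $\Div_\chi$ form a set of dimension at most $1+\dim\Div_{\chi-2}\leq g'-2+\chi$. So a general member of $\Div_\chi^o$ is a section. On the other hand, every component of $M_\chi$ has dimension at least $\chi(N)=g'-1+\chi$. This exceeds $g'-1+\chi/2$, so every component meets $\Div^o_\chi$. Hence $M_\chi$ is geometrically irreducible and birational to $\Div_\chi^o$.

(3) The generic fibre of $\Div^o_\chi\to P_\chi$ is a Severi--Brauer variety over $K(P_\chi)$. It has a point over an extension field if and only if the generic class is represented by a line bundle over that field. Consider the isomorphisms
$$
P_\chi\to P_{\chi+4},\ \ D\mapsto D+H,\qquad\qquad P_\chi\to P_{-\chi},\ \ D\mapsto D^\dagger,
$$
where $H$ is the pull-back of $\OO_{\PP^1}(1)$. They only involve dualizing and tensoring by line bundles defined over $K$, so they preserve this condition. A composition of these maps and their inverses identifies $P_\chi$ with $P_{\chi'}$. We obtain two Severi--Brauer varieties over the same field, with the same splitting fields. Each of them becomes a projective space over the function field of the other. So they are stably birational.
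\end{proof}

\section{A model for $\Sec_n$ and the stable rationality of $\Hur_g$}

We now apply Theorem \ref{quadrics} to the restriction of $\mathcal Z\to\mathcal Q$ to a section of $\mathcal Q$. The spaces $W_{-2}$, $W_0$, $W_2$ have dimensions $3$, $4$, $3$. Fix graded maximal isotropic subspaces $W'\supset W_{-2}$ and $W''\supset W_2$ with $W=W'\oplus W''$.

\begin{definition}
For $e\geq1$, let $\mathcal B_e$ be the set of isotropic $v=v'+v''$ in $\PP(H^0(W\tw{2e}))$ whose component $v'\in H^0(W'\tw{2e})$ vanishes nowhere.
\end{definition}

This is an open set in the space of sections of $\mathcal Q$. Each $v\in\mathcal B_e$ spans a subbundle $\OO(-e)\subset W\tw0$.

Suppose that $v$ avoids the subfibration of $\mathcal Q$ with fibre $V$. Let $\mathcal S_v$ and $\mathcal R_v$ be the kernels of $v$ on $S^+\tw{2e-\eps}$ and on $\Sigma\tw{2e-\eps}$. The form $\varphi_v$ on $\mathcal S_v$ is everywhere nondegenerate and has values in $\OO(e-\eps)$. So $\deg\mathcal S_v=4(e-\eps)$. By \eqref{complement}, $\mathcal S_v/\mathcal R_v\cong L^*\tw{2e-\eps}$, and so
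\begin{equation}\label{degR}
\deg\mathcal R_v=4(e-\eps)-2(2e-\eps)=-2\eps .
\end{equation}
The orthogonal complement of $\mathcal R_v$ in $\mathcal S_v$ is the subbundle
$$
\mathcal L_v:=v\cdot L\tw{-\eps}\cong\OO^2\oplus\OO(-\eps)^2 .
$$

\begin{proposition}\label{generalv}
The variety $\mathcal B_e$ is geometrically irreducible and consists of free sections. For general $v\in\mathcal B_e$, both $\mathcal R_v$ and $\mathcal L_v$ define quadric bundles of type $(e,\eps)$.
\end{proposition}

\begin{proof}
Given $v'$, isotropy means that $v''$ is a section of the kernel $\mathcal K$ of the surjection $v'\colon W''\tw{2e}\to\OO(2e)$. This kernel has rank $4$ and degree $3(e+\eps)$, and its summands have degree at most $e+\eps$. So they all have nonnegative degree, and $h^0(\mathcal K)$ does not depend on $v'$. Thus the cone over $\mathcal B_e$ is a vector bundle over a nonempty open set of $H^0(W'\tw{2e})$. The normal bundle of $v$ is an extension of $W'\tw{2e}/v'$ by $\mathcal K$, so it is globally generated.

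By freeness and Lemma \ref{veronese}, a general $v$ avoids $V$, and $\det q_v$ has simple zeros. By \eqref{complement} this is the discriminant of both $\mathcal L_v$ and $\mathcal R_v$. It remains to show that $\mathcal R_v\cong\OO^2\oplus\OO(-\eps)^2$. This is an open condition on the sections which avoid $V$, so one example is enough.

Let $v_1\in W_{-2}$ be general. It is not in $V$, which meets the plane $\PP(W_{-2})$ in a conic. The form $q_{v_1}$ is a general quadratic form on $L/L_{-1}$, so it has rank two. By \eqref{complement}, $\varphi_{v_1}$ has rank two on $R_{v_1}$ as well.

The weights of $S^+$ have the form $\frac12(\pm2\pm2\pm2\pm0\pm0)$, and those of $S^+_{v_1}$ are the ones with first sign negative. So $S^+_{v_1}$ has weights $1,-1,-3$ with multiplicities $2,4,2$. The quotient $S^+_{v_1}/R_{v_1}\cong L^*$ has weights $1,1,-1,-1$. Hence $R_{v_1}$ has a basis $r_1,\dots,r_4$ of weights $-1,-1,-3,-3$.

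The pure spinors in $\PP(R_{v_1})$ form a surface, and each of them is killed by a $\PP^4$ of vectors. Since $Q\cap v_1^\perp$ has dimension $7$, a general $v_0\in Q\cap v_1^\perp$ kills none of them. By (S2), the space $I=S^+_{v_0}\cap S^+_{v_1}$ then satisfies
$$
S^+=\Sigma\oplus I .
$$
The line through $v_0$ and $v_1$ avoids $V$. Indeed, an element of $L$ which is killed by a point of this line is orthogonal to both $I$ and $\Sigma$.

Write $r_i=v_1s_i$ with $s_i\in S^-$, and let $r_i'\in\Sigma$ be congruent to $v_0s_i$ modulo $I$. Since $v_0$ and $v_1$ anticommute and have square zero,
$$
(uv_1+v_0)(ur_i+r_i')=0\qquad\text{for all scalars }u .
$$
Let $t$ be the affine coordinate on $\PP^1$. Sections of $M\tw n$ are the polynomials in $t$ whose component of weight $w$ has degree at most $(n+\eps w)/2$. We put
$$
v=t^{e-\eps}v_1+v_0,\qquad \rho_i=t^{e-\eps}r_i+r_i',
$$
except that for $e=\eps=1$ we put $v=v_1$ and $\rho_i=r_i$. Then $v\in\mathcal B_e$. Its value at infinity is $v_1$, so it avoids $V$. Moreover $\rho_1,\rho_2$ are sections of $\mathcal R_v$, and $\rho_3,\rho_4$ are sections of $\mathcal R_v(\eps)$. They define an injective map $\OO^2\oplus\OO(-\eps)^2\to\mathcal R_v$, which is an isomorphism by \eqref{degR}.
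\end{proof}

Let $v$ be a general geometric point of $\mathcal B_e$. The quadric bundles of $\mathcal R_v$ and $\mathcal L_v$ have the same discriminant curve $Y$. Let $\Phi=\PP(F)$ and $\Phi'=\PP(F')$ be their varieties of lines. A section $x$ of the first quadric bundle is the same as a section $(x,v)$ of $\mathcal Z$. By (Q1) it corresponds to a line subbundle $\mathcal A\subset F$. It also determines the subbundle $x^*U\subset W\tw0$ of the vectors which kill $x$, and this subbundle contains $v$. The next lemma expresses $x^*U/v$ in terms of the second quadric bundle.

\begin{lemma}\label{triality}
The identification of the two discriminant curves and the bundle $F'$ can be chosen so that, for every section $x$,
$$
x^*U/v\cong\varpi_*(\mathcal A\otimes F').
$$
\end{lemma}

\begin{proof}
By (S3), the bundle $v^\perp/v$ of rank $8$ is a module over the even Clifford algebra of $\mathcal S_v$. The subbundles $\mathcal R_v$ and $\mathcal L_v$ are orthogonal, so their even Clifford algebras act on it and commute. By (Q2) these algebras are $\varpi_*\End F$ and $\varpi_*\End F'$.

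At the generic point of $\PP^1$ we have $\mathcal S_v=\mathcal R_v\oplus\mathcal L_v$. The product of the volume elements of the two summands acts on a half-spin module as a scalar. So the two centres have the same image at the generic point. Each centre is the integral closure of $\OO_{\PP^1}$ in this image, so the two images agree everywhere. This identifies the discriminant curves.

Thus $v^\perp/v$ is the direct image of a bundle of rank four on $Y$, which is a module over $\End(F\otimes F')$. Such a bundle is $F\otimes F'$ up to a line bundle, which we absorb in $F'$. So
$$
v^\perp/v=\varpi_*(F\otimes F').
$$
Now $x^*U/v$ and $\varpi_*(\mathcal A\otimes F')$ are both subbundles of $v^\perp/v$. It suffices to compare them at a general point of $\PP^1$. Mark with $\pm$ the fibres at the two points of $Y$ above it. The fibre of $\mathcal R_v$ is $F_+\otimes F_-$, and $x=\xi_+\otimes\xi_-$ with $\xi_\pm$ spanning $\mathcal A_\pm$. Clifford multiplication by $x$ maps $F_\pm\otimes F'_\pm$ to $F_\mp\otimes F'_\pm$. On the first factor it is a nonzero multiple of $\xi\mapsto(\xi\wedge\xi_\pm)\,\xi_\mp$. So its kernel, which is the fibre of $x^*U/v$, equals $(\mathcal A_+\otimes F'_+)\oplus(\mathcal A_-\otimes F'_-)$.
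\end{proof}

Let $n\equiv\eps\pmod2$. Consider the sections $(x,v)$ of $\mathcal Z$ such that $v\in\mathcal B_e$ and $x$ is given by a nowhere vanishing section of $\Sigma\tw n$. For general $v$, such an $x$ spans a subbundle $\OO(-m)\subset\mathcal R_v$ with $2m=n-2e+\eps$. By Lemma \ref{numerics} the corresponding section of $\Phi$ has $\sigma^2=n-e$. So its Euler characteristic is
$$
\chi=\chi(n,e):=n-5e+4 .
$$
Therefore the fibre of this space of sections over the generic point of $\mathcal B_e$ is the variety $M_\chi$ of Section 3, over the field $K=\QQ(\mathcal B_e)$.

\begin{definition}
For $\chi(n,e)\geq1$, we denote by $\mathcal M_{n,e}$ the closure of this fibre in the space of sections $(x,v)$.
\end{definition}

By Theorem \ref{quadrics}(2) and Proposition \ref{generalv}, $\mathcal M_{n,e}$ is a geometrically irreducible component of that space, and it is defined over $\QQ$.

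\begin{theorem}\label{model}
Let $n\geq3$ and $e\geq1$, and suppose that $\chi=\chi(n,e)$ satisfies $1\leq\chi\leq8$. Then $\Sec_n$ is not empty, and $\mathcal M_{n,e}$ is birational over $\QQ$ to $\Sec_n\times\PP^{8-\chi}$.
\end{theorem}

\begin{proof}
Let $(x,v)\in\mathcal M_{n,e}$ be general. By Theorem \ref{quadrics}(2) the class of $\sigma$ is general in $P_\chi$. So $\mathcal A$ and $N=\det F\otimes\mathcal A^{-2}$ are general line bundles of their degrees.

We have $\deg N=2g'-2+\chi$. The case $e=\chi=1$ is excluded by $n\geq3$, so $g'+\chi\geq3$. Hence $N\otimes\varpi^*\OO(-1)$ is general of degree at least $g'-1$, and its $H^1$ vanishes. Thus $\varpi_*N$ is globally generated. The normal bundle of $(x,v)$ in $\mathcal Z$ is an extension of the normal bundle of $v$ by $\varpi_*N$. So $(x,v)$ is free.

The divisor $\Delta=0$ is reduced on $\mathcal Z$, by Lemma \ref{normalform} and the smoothness of $\mathcal Z\to\mathcal X$. Our general section is therefore transversal to it. This means that $x\in\Sec_n$.

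By (S1), $\deg x^*U=-n$. So the bundle $(x^*U/v)(e)$ has rank $4$, degree $5e-n$ and Euler characteristic $8-\chi\geq0$. By Lemma \ref{triality} it is the direct image of a line bundle of fibre degree one on $\Phi'$. This line bundle is general in its component of the Picard scheme, because $\mathcal A$ is general. Theorem \ref{quadrics}(1), applied to $\mathcal L_v$, shows that its $H^1$ vanishes. Therefore
$$
h^1(x^*U(e))=0,\qquad h^0(x^*U(e))=9-\chi .
$$

Let $\Sec_n^o\subset\Sec_n$ be the open set where $h^1(x^*U(e))=0$. It is irreducible by Theorem \ref{dictionary}. Over it the spaces $H^0(x^*U(e))$ form a vector bundle of rank $9-\chi$. The pairs $(x,v)$ with $x\in\Sec^o_n$ and $v\in\mathcal B_e$ form an open set of its projectivization. They also form an open set of the space of sections of $\mathcal Z$, and this open set contains the general point of the component $\mathcal M_{n,e}$. Being irreducible, it is dense in $\mathcal M_{n,e}$.
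\end{proof}

Every $n\geq3$ satisfies the hypothesis for some $e$. So $\Sec_n$ is never empty, and $\Sec_{g+1}\approx\Hur_g$ for all $g\geq2$ by Theorem \ref{dictionary}.

\begin{corollary}\label{descent}
For every $n\geq3$, either $\Sec_n\approx\Sec_3$ or $\Sec_n\approx\Sec_4$.
\end{corollary}

\begin{proof}
Let $n,n'\geq3$ and $e\geq 1$. Suppose that $\chi=\chi(n,e)$ and $\chi'=\chi(n',e)$ lie between $1$ and $8$, and that $\chi'\equiv\pm\chi\pmod4$. Then $n$ and $n'$ have the same parity, so they give the same $\eps$. Theorems \ref{quadrics}(3) and \ref{model} yield
$$
\Sec_n\approx\mathcal M_{n,e}\approx\mathcal M_{n',e}\approx\Sec_{n'} .
$$
Now let $n\geq5$, and choose $e\geq1$ such that $3\leq\chi\leq7$.
\begin{itemize}
\item If $\chi$ is odd, we take $\chi'=\chi-2$ and get $\Sec_n\approx\Sec_{n-2}$.
\item If $\chi=6$, then $n=5e+2$. We take $\chi'=2$ and get $\Sec_{5e+2}\approx\Sec_{5e-2}$.
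\item If $\chi=4$, then $n=5e$. We take $\chi'=8$ and get $\Sec_{5e}\approx\Sec_{5e+4}$. Since $\chi(5e+4,e+1)=3$, the two previous cases give
$$
\Sec_{5e+4}\approx\Sec_{5e+2}\approx\Sec_{5e-2}.
$$
\end{itemize}
In each case we have replaced $n$ by a smaller integer which is at least $3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{base} below, $\Sec_3$ and $\Sec_4$ are rational over $\QQ$. So $\Hur_g\approx\Sec_{g+1}$ is stably rational by Corollary \ref{descent}. It dominates $\mathcal H_{g,5}$, which is therefore unirational.

The generic pair $(C,\eta)$ has no automorphisms, so it is defined over the function field of $\mathcal H_{g,5}$. The generic fibre of $\Hur_g\to\mathcal H_{g,5}$ is the variety of isomorphisms from the conic $C/\iota$ to $\PP^1$. The canonical map embeds this conic with degree $g-1$. If $g$ is even, this degree is odd, so the conic is split. Then $\Hur_g$ is birational to $\mathcal H_{g,5}\times\PGL_2$, and $\mathcal H_{g,5}$ is stably rational.
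\end{proof}

\begin{proof}[Proof of Corollary \ref{arith}]
The variety $\Hur_g$ is smooth and stably rational over $\QQ$. So its rational points are Zariski dense and satisfy weak approximation. They correspond to pairs over $\QQ$, because $\Hur_g$ is a fine moduli space. This proves (1).

The same moduli problem is represented by a smooth scheme over $\mathbb Z[1/10]$. Each pair $(C_p,\eta_p)$ gives an $\mathbb F_p$-point of this scheme. Its lifts to $\mathbb Z_p$ form a nonempty open subset of $\Hur_g(\QQ_p)$, and (2) follows by weak approximation.
\end{proof}

\section{The rationality of the spaces of sections in genus two and three}

It remains to treat the two cases at which the induction stops. The first corresponds to genus two, the case studied by Elkies in \cite{Elkies}. We give a direct proof of the statement we need.

\begin{proposition}\label{base}
The varieties $\Sec_3$ and $\Sec_4$ are rational over $\QQ$.
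\end{proposition}

\begin{proof}
We use the coordinates on $\Sigma$ given by
$$
\alpha=\sum\alpha_{i+j,k}\,a_i\otimes a_j\otimes b_k,\qquad
\beta=\sum\beta_{j,k+l}\,a_j\otimes b_k\otimes b_l .
$$
Five of the equations \eqref{pure} are
\begin{align*}
\alpha_{00}\alpha_{11}&=\alpha_{01}\alpha_{10}+\beta_{00}\beta_{02}-\beta_{01}^2,\\
\alpha_{00}\beta_{11}&=\alpha_{01}\beta_{10}+\alpha_{10}\beta_{01}-\alpha_{11}\beta_{00},\\
\alpha_{00}\beta_{12}&=\alpha_{01}\beta_{11}+\alpha_{10}\beta_{02}-\alpha_{11}\beta_{01},\\
\alpha_{00}\alpha_{20}&=\alpha_{10}^2-\beta_{00}\beta_{11}+\beta_{01}\beta_{10},\\
\alpha_{00}\alpha_{21}&=\alpha_{01}\alpha_{20}+\beta_{00}\beta_{12}+\beta_{02}\beta_{10}-2\beta_{01}\beta_{11}.
\end{align*}
For $\alpha_{00}=1$ they express five coordinates, one after the other, as polynomials in
\begin{equation}\label{free}
\beta_{00},\quad\alpha_{01},\quad\alpha_{10},\quad\beta_{01},\quad\beta_{10},\quad\beta_{02}.
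\end{equation}
The open set $\alpha_{00}\neq0$ of $X$ is not empty and has dimension six. So it is the affine space with coordinates \eqref{free}. In particular $X$ is rational over $\QQ$ (compare \cite[\S6]{LM}).

\medskip\noindent
\emph{The case $n=3$.} Here $\eps=1$, and the coordinates $\alpha_{ij},\beta_{ij}$ of a section of $\Sigma\tw3$ are binary forms of degree $i+j$. In particular $\alpha_{00}$ is a constant. The open set $\alpha_{00}\neq0$ of $\mathcal X$ is the total space of $\OO\oplus\OO(1)^4\oplus\OO(2)$. Its sections form an affine space of dimension $12$, which is open in the space of sections of $\mathcal X$. They are free, so a general one is transversal to $\Delta=0$ and lies in $\Sec_3$. Since $\Sec_3$ is irreducible, it is rational.

\medskip\noindent
\emph{The case $n=4$.} Here $\eps=0$, and $\Sec_4$ is an open set in the space of morphisms $\PP^1\to X$ of degree two. Let $Z^{(3)}$ be the variety of the quadruples $(v,x_0,x_1,x_\infty)$, where $v\in Q\setminus V$ has $\det q_v\neq0$ and the $x_i$ lie on the quadric surface $Z_v\subset X$. The $\PP^4$-bundle $Z\to X$ is rational of dimension $10$, and a smooth quadric surface with a rational point is rational. So $Z^{(3)}$ is rational over $\QQ$, of dimension $14$.

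A general quadruple determines a smooth plane section of $Z_v$, with a unique parametrization sending $0,1,\infty$ to $x_0,x_1,x_\infty$. This parametrized conic determines the quadruple, because $\gamma^+$ contracts the line through $x_0$ and $x_1$ to $v$. These conics cover $X$, so a general one is free. At a free conic the space of morphisms is smooth of dimension $2\cdot4+6=14$, by Lemma \ref{veronese}. Hence $Z^{(3)}$ is birational to a component of this space. A general member of the component is transversal to $\Delta=0$ and lies in $\Sec_4$. Since $\Sec_4$ is irreducible, it is birational to $Z^{(3)}$.
\end{proof}

\begin{thebibliography}{EVW}

\bibitem[A]{ACampo} N.~A'Campo, \emph{Tresses, monodromie et le groupe symplectique}, Comment. Math. Helv. 54 (1979), 318--327.

\bibitem[AC]{AC} E.~Arbarello, M.~Cornalba, \emph{Footnotes to a paper of Beniamino Segre}, Math. Ann. 256 (1981), 341--362.

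\bibitem[ABB]{ABB} A.~Auel, M.~Bernardara, M.~Bolognesi, \emph{Fibrations in complete intersections of quadrics, Clifford algebras, derived categories, and rationality problems}, J. Math. Pures Appl. 102 (2014), 249--291.

\bibitem[B]{Bhargava} M.~Bhargava, \emph{Higher composition laws I: A new view on Gauss composition, and quadratic generalizations}, Ann. of Math. 159 (2004), 217--250.

\bibitem[CLP]{CLP} F.~Catanese, M.~L\"onne, F.~Perroni, \emph{Irreducibility of the space of dihedral covers of the projective line of a given numerical type}, Rend. Lincei Mat. Appl. 22 (2011), 291--309.

\bibitem[CP]{CP} F.~Catanese, F.~Perroni, \emph{Dihedral Galois covers of algebraic varieties and the simple cases}, J. Geom. Phys. 118 (2017), 67--93.

\bibitem[Ch]{Chevalley} C.~Chevalley, \emph{The algebraic theory of spinors}, Columbia University Press, 1954.

\bibitem[E]{Elkies} N.~D.~Elkies, \emph{Families of genus-2 curves with 5-torsion}, in: LuCaNT: LMFDB, computation, and number theory, Contemp. Math. 796, Amer. Math. Soc., 2024.

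\bibitem[EVW]{EVW} J.~S.~Ellenberg, A.~Venkatesh, C.~Westerland, \emph{Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields}, Ann. of Math. 183 (2016), 729--786.

\bibitem[HT]{HT} B.~Hassett, Yu.~Tschinkel, \emph{Spaces of sections of quadric surface fibrations over curves}, in: Compact moduli spaces and vector bundles, Contemp. Math. 564, Amer. Math. Soc., 2012; arXiv:1111.1203.

\bibitem[Ko]{Kollar} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[Ku]{Kuznetsov} A.~Kuznetsov, \emph{On linear sections of the spinor tenfold, I}, Izv. Math. 82 (2018); arXiv:1801.00037.

\bibitem[LM]{LM} Y.~Liu, L.~Manivel, \emph{On linear sections of the spinor tenfold II}, arXiv:2504.21056.

\bibitem[M]{Miranda} R.~Miranda, \emph{Triple covers in algebraic geometry}, Amer. J. Math. 107 (1985), 1123--1158.

\end{thebibliography}

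\end{document}
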